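# NORM GROUPS IN SIMPLE THEORIES

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Let $K$ be a field of characteristic zero with a simple theory. The norm group of every quadratic extension of $K$ has finite index. Hence $K$ has only finitely many quaternion algebras, and every quadratic form over $K$ in five variables is isotropic. If $K$ contains the roots of unity, then all norm groups have finite index, the $n$-torsion of the Brauer group is finite for every $n$, and $K$ has cohomological dimension at most two. No rank, boundedness or largeness is assumed.

## INTRODUCTION

Wagner [W1, Question 4.9] asked whether supersimple division rings are commutative, and whether supersimple fields are bounded and pseudo-algebraically closed (PAC). Boundedness follows from work of Pillay and Poizat [PP]. Pillay, Scanlon and Wagner [PSW] proved that supersimple fields have trivial Brauer group and that supersimple division rings are commutative. Their argument starts from the fact that the $n$-th powers have finite index in the multiplicative group.

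Without a rank, much less is known. Large simple fields are bounded [PW]. In positive characteristic, simple fields have finitely many Artin-Schreier extensions [KSW], simple division rings are finite-dimensional over their centre [Mi], and infinite stable fields are separably closed [CFTY]. In characteristic zero, however, Conant, Freitag, Terry, Tran, Walsberg and Ye [CFTTWY] have constructed a stable field in which the squares have infinite index, conditionally on an announced proof of the geometric Lang conjecture. So the powers can no longer be expected to have finite index. We show that the norms still do.

**Theorem.** *Let $K$ be a field of characteristic zero definable in a simple theory, and $\ell$ a prime. Suppose that $\ell=2$, or that $K$ contains all $\ell$-power roots of unity. Then:*

(1) *the norm group of every cyclic extension of degree $\ell$ has finite index in $K^\times$;*

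(2) *$\mathrm{Br}(K)[\ell^k]$ is finite for every $k$;*

(3) *$\mathrm{cd}_\ell(K)\le 2$.*

This falls short of showing that the Brauer group vanishes, and it does not settle the PAC question. Corollary 4.5 describes the only way in which $\mathrm{Br}(K)[\ell]$ could still be non-zero.

Both cases rest on the same idea. A norm group of infinite index allows a single formula to recover information about $x$ from a power $x^n$, uniformly in $n$, and this leads to the tree property or to an infinite chain of uniformly definable subgroups. For $\ell=2$ the powers are taken in a twisted multiplicative group, where they are the rational functions of Rédei [Ré]. In the presence of roots of unity we use ordinary powers and the Steinberg relation. Our references for simple theories are [KP, W2].

## 1. GENERIC ELEMENTS AND NORM GROUPS

In Sections 1–3 we work in the monster model of a simple theory $T$, with imaginaries, and $K$ is a $\emptyset$-definable field of characteristic zero. An element $x$ of a $\emptyset$-definable abelian group $G$ is *generic over $A$* if $gx$ is independent from $Ag$ whenever $g\in G$ is independent from $x$ over $A$. An $A$-definable set is *generic* if it contains an element generic over $A$.

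**Fact 1.1.** [Pi] *Let $G$ be a $\emptyset$-definable abelian group.*

(1) *The generic types over $A$ form a non-empty closed set. A tuple is generic in $G^n$ over $A$ iff its coordinates are generic and independent over $A$.*

(2) *Genericity is preserved by restriction, non-forking extension, inversion, and translation by parameters. Every element is a product of two generic elements.*

(3) *A coset of a definable subgroup is generic iff the subgroup has finite index. The generic elements of a subgroup of finite index are generic in $G$.*

**Fact 1.2.** [PSW, §3] *The additive and the multiplicative group of $K$ have the same generic elements. If $U\le K^\times$ is definable of finite index, then $aU+bU\supseteq K^\times$ for all $a,b\in K^\times$.*

So we may speak of generic elements and generic tuples of $K$. If $x$ is generic over $A$, so is its image under any Möbius transformation defined over $A$.

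**Lemma 1.3.** *Let $(X_d:d\in D)$ be an $A$-definable family of non-generic subsets of $G$. Then there is $m<\omega$ such that no $X_d$ contains all coordinates of an $m$-tuple generic over $A$.*

*Proof.* Otherwise Fact 1.1(1) and compactness yield $d\in D$ and elements $g_i\in X_d$, for $i<|T|^+$, which are generic and independent over $A$. By local character some $g_i$ is independent from $d$ over $A$. It is generic over $Ad$, so $X_d$ is generic. □

**Corollary 1.4.** *Let $S\le K^\times$ be $A$-definable of infinite index. Then there is $m<\omega$ with the following property: if $\bar c\in K^m$ is generic over $Ax$ and $x'-c_i\in(x-c_i)S$ for all $i$, then $x'=x$.*

*Proof.* For $d\neq0$ the set $X_d=\{g\in K^\times:1+d/g\in S\}$ is not generic, since $S$ is not. Let $m$ be given by Lemma 1.3. If $x'\ne x$, the generic tuple $(x-c_i:i<m)$ has all its coordinates in $X_{x'-x}$, a contradiction. □

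**Lemma 1.5.** *If $X\subseteq G$ is $A$-definable and generic, and $(t_j:j<\omega)$ is an $A$-indiscernible sequence in $G$, then $\bigcap_{j<N}t_j^{-1}X$ is generic for every $N<\omega$.*

*Proof.* Choose $x$ generic over $At_0$ with $t_0x\in X$. Then $x$ is independent from $t_0$ over $A$. By the chain condition for forking in simple theories, there is $x'$ independent from the whole sequence over $A$ with $x't_j\equiv_A xt_0$ for all $j$. This element is generic over $A$ and the sequence, and lies in the intersection. □

Let $\ell$ be a prime, and suppose $K$ contains a primitive $\ell$-th root of unity, which we fix. For $a,b\in K^\times$ write $(a,b)\in\mathrm{Br}(K)[\ell]$ for the class of the symbol algebra of degree $\ell$. We recall from [GS] that the symbol is bimultiplicative and antisymmetric, and satisfies the Steinberg relation $(a,1-a)=0$. Moreover $(a,b)=0$ iff $b$ is a norm from $K[X]/(X^\ell-a)$.

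**Definition 1.6.** Put
$$S_a=\{b\in K^\times:(a,b)=0\},\qquad H=\{a\in K^\times: S_a\text{ has finite index in }K^\times\}.$$

The groups $S_a$ are uniformly definable. By [W1, Lemma 1.6] there is a bound on those of their indices which are finite, so $H$ is $\emptyset$-definable. Since $S_{aa'}\supseteq S_a\cap S_{a'}$ and $S_{a^{-1}}=S_a$, it is a subgroup of $K^\times$, and it contains the $\ell$-th powers. Our aim is to show that $H=K^\times$.

## 2. QUADRATIC EXTENSIONS

In this section $\ell=2$, so $S_a$ consists of the non-zero elements of the form $u^2-av^2$.

**Proposition 2.1.** *If $S_a$ has infinite index in $K^\times$, then $S_{-3a}/K^{\times2}$ is finite.*

*Proof.* Add $a$ to the language, and put $S=S_a$ and $b=-3a$. Note that $a$ is not a square.

Let $E=K[X]/(X^2-b)$, let $\beta$ be the class of $X$, and put $C=E^\times/K^\times$. We identify the class of $x+\beta$ with $x$, and the class of $1$ with $\infty$. Thus $C$ consists of $\infty$ and all $x\in K$ with $x^2\ne b$, and the group law is
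$$x\oplus y=\frac{xy+b}{x+y}.$$
We write $[n]$ for multiplication by $n$ in $C$. Its kernel is finite for $n>0$, because $x\mapsto(x+\sqrt b)/(x-\sqrt b)$ embeds $C$ in the multiplicative group of a field.

The generic elements of $C$ are those of $K$. Indeed, translations of $C$ are Möbius transformations, so a generic element of $K$ is generic in $C$. Conversely, let $y$ be generic in $C$ over $A$, and take $x$ generic in $K$ over $Ay$. Then $t=y\ominus x$ is independent from $x$ over $A$, so $y=x\oplus t$ is generic in $K$ over $A$.

The map $[3]$ is given by the Rédei function
$$\rho(x)=\frac{x^3-9ax}{3(x^2-a)}.$$
It has no pole in $K$, so $[3]$ is injective. Direct expansion gives
$$\rho(x)-\rho(c)=(x-c)\,\frac{(xc+3a)^2-a(x-c)^2}{3(x^2-a)(c^2-a)}.$$
For $x\neq c$ the last fraction lies in $3S$. Hence the iterates of $\rho$ satisfy
$$\rho^k(x)-\rho^k(c)\in 3^k(x-c)S\qquad\text{for all distinct }x,c\in K.\tag{$*$}$$

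Let $m$ be given for $S$ by Corollary 1.4. For $\bar c\in K^m$ and $k<\omega$, consider the formula
$$\theta_k(x,y):\qquad x,y\in K\ \wedge\ \bigwedge_{i<m}\big[\,x\ne c_i\ \wedge\ y-\rho^k(c_i)\in3^k(x-c_i)S\,\big].$$
All the $\theta_k$ are instances of a single formula, with parameters $\bar c$, $\rho^k(\bar c)$ and $3^k$. By $(*)$ and Corollary 1.4 they have the following properties.

(i) If $x\in K$ is not one of the $c_i$, then $\theta_k(x,\rho^k(x))$ holds.

(ii) If $\bar c$ is generic over $x$, then $\theta_k(x,y)\wedge\theta_k(x',y)$ implies $x'=x$.

(iii) If $\rho^k(\bar c)$ is generic over $y$, then $\theta_k(x,y)\wedge\theta_k(x,y')$ implies $y'=y$.

*Claim 1. The subgroup $[3]C$ has finite index in $C$.*

Suppose not. Choose $t_j\in C\setminus[3]C$, for $j<\omega$, in distinct cosets of $[3]C$, and choose $\bar c$ generic over all the $t_j$. Let $r_k(y)$ be the unique $x$ with $\theta_k(x,y)$, whenever there is exactly one. These partial functions are uniformly definable. For $\eta\in\omega^k$ put $t_\eta=\bigoplus_{i<k}[3^i]t_{\eta(i)}$, and attach to the node $\eta^\frown j$ the formula
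$$y\in C\ \wedge\ r_k(y\ominus t_\eta)\text{ is defined and lies in }t_j\oplus[3]C.$$
The formulas attached to distinct successors of $\eta$ are pairwise inconsistent.

If $\nu\in\omega^{<\omega}$ extends $\eta^\frown j$, then $t_\nu\ominus t_\eta=[3^k]x$ for some $x\in t_j\oplus[3]C$ in the group generated by the $t_i$. In particular $x\ne\infty$ and $\bar c$ is generic over $x$. So $r_k(t_\nu\ominus t_\eta)=x$ by (i) and (ii). Thus $t_\nu$ satisfies all formulas along $\nu$, and every branch is consistent. This is the tree property, contradicting simplicity.

*Claim 2. The subgroups $[3^k-1]C$, for $k\geq1$, are uniformly definable.*

By Claim 1, $[3^k]$ is an isomorphism from $C$ onto a subgroup of finite index. So it takes generic tuples to generic tuples, over any set of parameters. Fix a generic $\bar c$. For $x\in C$ let $f_k(x)$ be the unique $y$ with $\theta_k(x,y)$, whenever there is exactly one. By (i), $f_k(x)=[3^k]x$ wherever $f_k$ is defined.

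Suppose $x$ is generic over $\bar c$. Then $\bar c$ is generic over $x$. Hence $\rho^k(\bar c)$ is generic over $x$, and so over $\rho^k(x)$. By (i) and (iii), $f_k(x)$ is defined. Every element of $C$ is a sum of two such $x$, so
$$[3^k-1]C=\{(f_k(x)\ominus x)\oplus(f_k(x')\ominus x'):x,x'\in\mathrm{dom}f_k\}.$$
This proves the claim.

Now put $n_j=3^{2^j}-1$, so that $2n_j$ divides $n_{j+1}$. The groups $[n_j]C$ form a descending chain. By Claim 2 and the chain condition on uniformly definable subgroups [W1, §1], there is $j$ with
$$[n_j]C=[n_{j+1}]C\subseteq[2n_j]C.$$
Then $C$ is the sum of $[2]C$ and the finite kernel of $[n_j]$, so $[2]C$ has finite index. Finally, the norm of $E$ induces a surjection $C\to S_b/K^{\times2}$ which kills $[2]C$. □

**Theorem 2.2.** *The norm group of every quadratic extension of $K$ has finite index in $K^\times$.*

*Proof.* Suppose $a\in K^\times\setminus H$. If $x$ is generic over $a$, then one of $x$ and $ax$ lies outside $H$, so $K^\times\setminus H$ is generic. Choose a generic triple $(b_1,b_2,u)$ with $-b_1/3\notin H$ and $-b_2/3\notin H$. By Proposition 2.1, both groups $S_{b_i}/K^{\times2}$ are finite.

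Put $v_i=b_i/u$ and $s=u-v_1-v_2$. Then $(u,v_1,v_2)$ and $(s,v_1,v_2)$ are generic triples. Therefore $w=s^2-4v_1v_2$ is generic, as it is obtained from $v_2$ by an affine transformation over $s,v_1$. On the other hand,
$$w=(u+v_1-v_2)^2-4b_1=(u-v_1+v_2)^2-4b_2,$$
so $w\in S_{b_1}\cap S_{b_2}$.

It follows that the coset $wK^{\times2}$, as an imaginary element, is algebraic over $b_1$ and also over $b_2$. Since $b_1$ and $b_2$ are independent, it lies in $\mathrm{acl}(\emptyset)$. This coset contains the generic element $w$, so $K^{\times2}$ has finite index. But $K^{\times2}\le S_a$, a contradiction. □

## 3. KUMMER EXTENSIONS

In this section $\ell$ is any prime, and $K$ contains all $\ell$-power roots of unity. Each of them is then an $\ell$-th power. So if $n$ is a power of $\ell$ and $w\in K^\times$ satisfies $w^n\ne1$, the Steinberg relation gives
$$(w,1-w^n)=\sum_{\zeta^n=1}(w,1-\zeta w)=\sum_{\zeta^n=1}(\zeta w,1-\zeta w)=0.\tag{$**$}$$
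When $1-w^n\notin H$, this confines $w$ to a subgroup of infinite index which is read off from $w^n$, uniformly in $n$. The next lemma shows that this happens often enough. Its proof is Fréchet's classical method of differences.

**Lemma 3.1.** *Suppose $H\ne K^\times$, and let $n>1$ be a power of $\ell$. Then the set*
$$Y_n=\{w\in K^\times:1-w^n\in K^\times\setminus H\}$$
*is generic.*

*Proof.* Suppose not. Let $\psi:K^\times\to K^\times/H$ be the projection. We write the quotient additively; it has exponent $\ell$. By assumption $\psi(1-w^n)=0$ for every generic $w$. Hence
$$\sum_{\zeta^n=1}\psi(x-\zeta y)=\psi(x^n-y^n)=0$$
for every generic pair $(x,y)$.

Fix such a pair, and let $F\subseteq\mathrm{acl}(\emptyset)$ be the subfield generated by the $n$-th roots of unity. For $t\in F$ put $g_\zeta(t)=\psi(x-\zeta y+t)$. As $(x+r,y+s)$ is generic for all $r,s\in F$, we get
$$\sum_{\zeta^n=1}g_\zeta(r-\zeta s)=0\qquad\text{for all }r,s\in F.$$
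For $\zeta\ne1$ and $h\in F$, translating $(r,s)$ by $\frac h{\zeta-1}(\zeta,1)$ fixes $r-\zeta s$ and adds $h$ to $r-s$. Taking one such difference for each $\zeta\ne1$ removes all terms except $g_1$. Thus
$$\Delta_{h_1}\cdots\Delta_{h_{n-1}}g_1=0\qquad\text{for all }h_1,\dots,h_{n-1}\in F,$$
where $\Delta_hg(t)=g(t+h)-g(t)$.

Suppose all $d$-fold differences of $g_1$ vanish, where $d\ge2$. Then $\Delta_{h_1}\cdots\Delta_{h_{d-1}}g_1$ is a constant, which depends additively on $h_1$. Since $F$ is divisible and $K^\times/H$ has exponent $\ell$, this constant is zero. By descending induction, $g_1$ is constant. In particular $1+1/(x-y)\in H$.

Now let $w$ be any generic element, take $y$ generic over $w$, and put $x=y+1/(w-1)$. Then $(x,y)$ is a generic pair, whence $w\in H$. So $H$ contains all generic elements, and $H=K^\times$, a contradiction. □

**Theorem 3.2.** *If $K$ contains all $\ell$-power roots of unity, then every $S_a$ has finite index in $K^\times$.*

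*Proof.* Suppose $H\neq K^\times$. We show that the formula
$$\varphi(y;u,v):\qquad 1-uy\in K^\times\setminus H\ \wedge\ v\in S_{1-uy}$$
has the tree property.

The cosets $cS_a$, for $c\in K^\times$ and $a\in K^\times\setminus H$, form a $\emptyset$-definable family of non-generic sets. Let $m$ be given for this family by Lemma 1.3. Let $(t_{i,j}:i,j<\omega)$ be a Morley sequence in a generic type of $K$, ordered lexicographically. Each row $(t_{i,j}:j<\omega)$ is then indiscernible over the other rows.

Fix $N<\omega$, and consider $k<N$. Starting with the set $Y_{\ell^{k+1}}$, which is generic by Lemma 3.1, apply Lemma 1.5 successively to the sequences $(t_{i,j}^{\ell^{i-k}}:j<\omega)$ for $i=k,\dots,N-1$. This yields $c_k\in K^\times$ such that
$$w_{k,\nu}:=c_k\prod_{k\le i<N}t_{i,\nu(i)}^{\ell^{i-k}}\ \in\ Y_{\ell^{k+1}}\qquad\text{for all }\nu\in N^N.$$
For $\eta\in N^k$ with $k\le N$, put $y_\eta=\prod_{i<k}t_{i,\eta(i)}^{\ell^{i+1}}$. If $k<N$ and $j<N$, attach to the node $\eta^\frown j$ the formula $\varphi(y;u_\eta,v_{k,j})$, where
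$$u_\eta=c_k^{\ell^{k+1}}/y_\eta,\qquad v_{k,j}=c_kt_{k,j}.$$

Suppose $\nu\in N^N$ extends $\eta^\frown j$, and write $w=w_{k,\nu}$ and $n=\ell^{k+1}$. Then $u_\eta y_\nu=w^n$, so $1-u_\eta y_\nu\in K^\times\setminus H$. As $w/v_{k,j}$ is an $\ell$-th power, $(**)$ gives
$$(v_{k,j},1-u_\eta y_\nu)=(w,1-w^n)=0.$$
Hence $y_\nu$ satisfies all formulas along the branch $\nu$.

On the other hand, suppose some $y$ satisfies $\varphi(y;u_\eta,v_{k,j})$ for $m$ distinct values of $j$, and put $a=1-u_\eta y$. Then $a\notin H$, and the corresponding elements $t_{k,j}$ form a generic $m$-tuple with all coordinates in $c_k^{-1}S_a$. This contradicts the choice of $m$. So the formulas attached to the successors of any node are $m$-inconsistent.

Neither $\varphi$ nor $m$ depends on $N$. By compactness $\varphi$ has the tree property, contradicting simplicity. □

## 4. THE BRAUER GROUP

The finite indices in Theorems 2.2 and 3.2 are uniformly bounded, so both theorems transfer from the monster model to every model. So does the second statement of Fact 1.2. From now on $K$ is any field of characteristic zero definable in a model of a simple theory. Its finite extensions are interpretable, so the results apply to them as well.

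We call a prime $\ell$ *admissible* for $K$ if $\ell=2$ or $K$ contains all $\ell$-power roots of unity. By Kummer theory, Theorems 2.2 and 3.2 give part (1) of the main theorem. We now prove the other two parts.

**Theorem 4.1.** *If $\ell$ is admissible, then $\mathrm{Br}(K)[\ell^k]$ is finite for every $k$.*

*Proof.* We follow B. H. Neumann's argument for groups with boundedly finite conjugacy classes. The groups $(a,K^\times)\cong K^\times/S_a$ have bounded finite order. Choose $a_0$ such that $B=(a_0,K^\times)$ has maximal order, say $B=\{(a_0,y_i):i<r\}$. The group $U=\bigcap_{i<r}S_{y_i}$ has finite index.

For $u\in U$ we have $(a_0u,y_i)=(a_0,y_i)$ for all $i$, so $(a_0u,K^\times)\supseteq B$. Equality holds by maximality, whence $(u,K^\times)\subseteq B$. If $g_1,\dots,g_s$ represent the cosets of $U$, it follows that all symbols lie in the finite group $B+\sum_i(g_i,K^\times)$.

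By the Merkurjev-Suslin Theorem [MS], the symbols generate $\mathrm{Br}(K)[\ell]$, which is therefore finite. The general case follows by induction on $k$, using multiplication by $\ell$. □

**Theorem 4.2.** *If $\ell$ is admissible, then $\mathrm{cd}_\ell(K)\le2$.*

*Proof.* Let $a,b,c\in K^\times$. Since $S_a$ has finite index, Fact 1.2 yields $s,s'\in S_a$ with $bs+cs'=1$. In Milnor $K$-theory modulo $\ell$ we have $\{a,s\}=\{a,s'\}=0$, so
$$\{a,b,c\}=\{a,bs,cs'\}=0.$$
By the norm residue isomorphism [Vo], $H^3(K,\mathbb Z/\ell)=0$. The same holds for every finite extension of $K$. Passing to the limit, $H^3(P,\mathbb Z/\ell)=0$ for a Sylow pro-$\ell$ subgroup $P$ of the absolute Galois group. This means that $\mathrm{cd}_\ell(K)\le 2$. □

**Corollary 4.3.** *Every quadratic form over $K$ in five variables is isotropic. There are only finitely many quaternion algebras over $K$ up to isomorphism, and they represent all of $\mathrm{Br}(K)[2]$.*

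*Proof.* We may assume that the form is $\langle a_1,\dots,a_5\rangle$ with all $a_i\ne0$. Take $\ell=2$ and $U=S_{-a_1a_2}\cap S_{-a_3a_4}$, which has finite index by Theorem 2.2. The form $\langle a_1,a_2\rangle$ represents every element of $a_1U$, and $\langle a_3,a_4\rangle$ represents every element of $a_3U$. By Fact 1.2 we have $-a_5\in a_1U+a_3U$, so the form is isotropic.

In particular all Albert forms are isotropic, so by Albert's theorem [GS] the classes of quaternion algebras form a subgroup of $\mathrm{Br}(K)$. This subgroup is $\mathrm{Br}(K)[2]$ by [MS], and it is finite by Theorem 4.1. □

**Corollary 4.4.** *Suppose $K$ contains all roots of unity. Then $\mathrm{cd}(K)\le2$, the group $\mathrm{Br}(K)[n]$ is finite for every $n$, and $N_{L/K}(L^\times)$ has finite index in $K^\times$ for every finite extension $L$. In particular, $K$ has only finitely many central division algebras of each finite dimension.*

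*Proof.* Every prime is admissible, so only the statement about norms needs an argument. We may assume that $L/K$ is Galois. The group $Q=K^\times/N_{L/K}(L^\times)$ is killed by $[L:K]$, so it suffices to show that its $\ell$-primary part is finite for each $\ell$.

Let $E$ be the fixed field of a Sylow $\ell$-subgroup of $\mathrm{Gal}(L/K)$. Then $L/E$ is a tower of Kummer extensions of degree $\ell$, so $N_{L/E}(L^\times)$ has finite index in $E^\times$ by Theorem 3.2. Hence $N_{E/K}(E^\times)$ has finite image in $Q$. This image contains all $[E:K]$-th powers, and therefore the $\ell$-primary part. □

**Corollary 4.5.** *Suppose $\ell$ is admissible and $\mathrm{Br}(K)[\ell]\ne0$. Then there are $a_0,a_1,\ldots\in K^\times$ such that the groups $\bigcap_{i\le n}S_{a_i}$ form an infinite strictly descending chain of subgroups of finite index.*

*Proof.* Otherwise $R=\bigcap_aS_a$ is a finite intersection, and so is definable of finite index. Given $a,b\in K^\times$, Fact 1.2 yields $r,r'\in R$ with $ar+br'=1$. Then $(a,b)=(ar,br')=0$, and $\mathrm{Br}(K)[\ell]=0$ by [MS]. □

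This is the same kind of failure of the chain condition on intersections as in the example of [W1, §1]. It is impossible in a stable theory, but simplicity alone does not forbid such chains.

**Question 4.6.** *Can the norm groups of a simple field of characteristic zero form such a chain? In particular, is there a quaternion division algebra with a simple theory?*

**Question 4.7.** *Does Theorem 4.1 hold for odd $\ell$ without any assumption on roots of unity?*
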